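\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corol}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\oo}{\mathcal O}
\newcommand{\pD}[1]{{}^pD^{\leq #1}}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\NS}{NS}

\begin{document}

\title[Barth--Larsen theorems in ample vector bundles]{Barth--Larsen theorems for subvarieties of ample vector bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lazarsfeld showed that a smooth projective $n$-fold lying in an ample vector bundle of rank $e$ over another smooth projective $n$-fold has the complex cohomology of the base up to degree $n-e$. We prove that the same holds for integral cohomology and for homotopy groups. We also treat subvarieties with arbitrary singularities, for which we find the optimal range. The proofs rest on a vanishing theorem for constructible sheaves which descends along finite coverings.
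\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Barth \cite{Bar70}, a smooth subvariety of projective space of dimension $n$ and codimension $e$ has the complex cohomology of the ambient space in degrees at most $n-e$. Lazarsfeld found that this is a special case of a statement about ample vector bundles \cite{Laz80}; see also \cite[\S7.1]{Laz04}.

\begin{theorem}[\textbf{Lazarsfeld}]\label{laz}
Let $Y$ be a smooth connected complex projective variety of dimension $n$, and let $V$ be the total space of an ample vector bundle $E$ of rank $e\geq1$ on $Y$. If $X\subset V$ is a smooth connected projective subvariety of dimension $n$, then the projection $f:X\to Y$ induces isomorphisms
\[H^i(Y,\CC)\simeq H^i(X,\CC),\quad i\leq n-e.\]
\end{theorem}

Barth's theorem is the case $Y=\PP^n$, $E=\oo(1)^{\oplus e}$, since then $V$ is the complement of a linear subspace of dimension $e-1$ in $\PP^{n+e}$. Theorem \ref{laz} was extended to $k$-ample bundles by Kim \cite{Kim96}. It is the source of the Barth-type theorems for coverings of homogeneous spaces in \cite{Laz80,Kim96,KM99,Deb06,DF26}. Its proof uses the hard Lefschetz theorem, through the work of Bloch and Gieseker \cite{BG71}, and for this reason it does not apply to integer coefficients.

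In projective space much more is true. Larsen \cite{Lar73} proved Barth's theorem for homotopy groups, and Fulton and Lazarsfeld \cite{FL81} extended it to local complete intersections. These arguments depend on the homogeneity of the ambient space. To our knowledge it has remained open whether Theorem \ref{laz} itself holds for integral cohomology, or for homotopy groups. We show that it does. Recall that a map is \emph{$c$-connected} if it is bijective on $\pi_i$ for $i<c$ and surjective on $\pi_c$.

\begin{theorem}\label{main}
In the situation of Theorem \ref{laz}, the map $f$ is $(n-e+1)$-connected. In particular,
\[\pi_i(X)\simeq\pi_i(Y)\quad\text{and}\quad H^i(Y,\ZZ)\simeq H^i(X,\ZZ),\quad i\leq n-e.\]
\end{theorem}

The bundle $E$ is not assumed to be globally generated or to carry a positive metric, and the degree of $f$ is arbitrary. Theorem \ref{main} is the case $r=e$ of the first part of the following result, in which $X$ may be singular and reducible.

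\begin{theorem}\label{sing}
Let $Y$, $E$ and $V$ be as in Theorem \ref{laz}, and let $X\subset V$ be a non-empty compact algebraic subset of pure dimension $n$.
\begin{enumerate}
\item If $X$ is locally the common zero set of $r$ regular functions on $V$, then $f:X\to Y$ is $(n-r+1)$-connected.
\item In all cases, $f$ is $\lfloor n/e\rfloor$-connected.
\end{enumerate}
\end{theorem}

For subvarieties of projective space, bounds of this shape go back to Faltings \cite{Fal80} and Lyubeznik \cite{Lyu93}. The second bound is optimal for every $Y$ and every globally generated ample $E$; see Remark \ref{sharp}.

The proof starts from the observation that $f$ acquires a section after base change along $f$ itself. The complement of this section is the non-vanishing locus of a section of an ample bundle, so Sommese's argument \cite{Som78} bounds its cohomological dimension. One cannot return to $Y$ by a trace argument without inverting the degree of $f$. However, a vanishing theorem that holds for \emph{all} constructible sheaves does descend. This leads to the following statement, where $Y$ may be singular and the sheaves need not have finitely generated stalks.

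\begin{theorem}\label{sheaf}
Let $V$ be the total space of an ample vector bundle of rank $e\geq1$ on a complex projective variety $Y$. Let $X\subset V$ be a compact algebraic subset such that $f:X\to Y$ is surjective, and let $F$ be a weakly constructible sheaf on $Y$ with $\dim\Supp F\leq d$. Then the natural map
\[H^i(X,f^!F)\longrightarrow H^i(Y,F)\]
is bijective for $i>t$ and surjective for $i=t$, in each of the following cases:
\begin{enumerate}
\item $X$ is locally the common zero set of $r$ regular functions on $V$, and $t=d+r-1$;
\item $Y$ is normal and irreducible, $X$ has pure dimension $\dim Y$, and $t=2d-\lfloor d/e\rfloor$.
\end{enumerate}
\end{theorem}

This gives Theorem \ref{sing} for homology with coefficients in any local system on $Y$. A separate argument is needed to show that $f$ is injective on fundamental groups. There we descend covering spaces from $X$ to $Y$, by studying how the sheets of $X$ meet over a Galois closure.

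Sections 2 and 3 contain the facts we need about constructible sheaves and about zero loci. In Section 4 we prove Theorem \ref{sheaf} when $X$ contains a section or is a union of sections, and in Section 5 we deduce the general case. Section 6 treats fundamental groups and completes the proof of Theorem \ref{sing}. Applications and examples are in Section 7.

\section{Constructible sheaves and Artin vanishing}

In this section we fix terminology and recall some standard results. Our references are \cite[Chapters III, VIII and X]{KS90} and \cite[Chapters 4 and 6]{Sch03}. A variety is a reduced separated scheme of finite type over $\CC$, not necessarily irreducible. Sheaves are sheaves of abelian groups in the classical topology.

\subsection{The support condition}
A sheaf $F$ on a variety $W$ is \emph{weakly constructible} if it is locally constant on each member of a finite partition of $W$ into locally closed algebraic subsets. There is no finiteness condition on the stalks. These sheaves form an abelian category, and bounded complexes with weakly constructible cohomology are preserved by $g^*$, $g^!$, $Rg_*$ and $Rg_!$ for every morphism $g$ of varieties. One has
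\begin{equation}\label{trivial}
H^i(W,F)=0,\quad i>2\dim\Supp F.
\end{equation}
Let $\pD d(W)$ be the class of such complexes $K$ with
\[\dim\Supp\mathcal H^jK\leq d-j\quad\text{for all }j,\]
where $\dim\emptyset=-\infty$. It is closed under extensions, and it contains every weakly constructible sheaf whose support has dimension at most $d$.

\begin{theorem}[Artin vanishing, {\cite[\S10.3]{KS90}, \cite[Chapter 6]{Sch03}}]\label{artin}
If $g:W\to W'$ is an affine morphism, then $Rg_*$ maps $\pD d(W)$ to $\pD d(W')$. In particular, if $W$ is affine and $K\in\pD d(W)$, then $H^i(W,K)=0$ for $i>d$.
\end{theorem}

\begin{lemma}\label{shriek}
Let $p:V\to Y$ be a vector bundle of rank $e$. Let $X\subset V$ be a closed subset which is locally the common zero set of $r$ regular functions, and put $f=p|_X$. Then $f^!$ maps $\pD d(Y)$ to $\pD{d+r-e}(X)$.
\end{lemma}

\begin{proof}
The functor $p^*$ maps $\pD d$ to $\pD{d+e}$, so $p^!=p^*[2e]$ maps $\pD d$ to $\pD{d-e}$. Let $\iota$ be the inclusion of the zero set of one regular function on a variety, and $j$ the inclusion of its complement. Since $j$ is affine, Theorem \ref{artin} and the triangle
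\[\iota_*\iota^!K\longrightarrow K\longrightarrow Rj_*j^*K\xrightarrow{+1}\]
show that $\iota^!$ maps $\pD a$ to $\pD{a+1}$ for all $a$. The assertion is local on $V$, and follows by applying this $r$ times.
\end{proof}

\subsection{Homology with local coefficients}
Let $W$ be a compact variety with topological dualizing complex $\mathbb D_W$, and let $L$ be a local system on $W$ of any rank. Then $H_i(W,L)=H^{-i}(W,L\otimes^{\mathbf L}\mathbb D_W)$. If $Y$ is smooth and compact of dimension $n$, then $\mathbb D_Y=\ZZ[2n]$. Hence for a morphism $f:X\to Y$ with $X$ compact and a local system $L$ on $Y$, the adjunction map
\begin{equation}\label{homology}
H^{2n-i}(X,f^!L)\longrightarrow H^{2n-i}(Y,L)
\end{equation}
is the push-forward $H_i(X,f^*L)\to H_i(Y,L)$. For a closed algebraic subset $Z\subset Y$ we also have Lefschetz duality,
\begin{equation}\label{lefschetz}
H_i(Y,Z;L)\simeq H^{2n-i}(Y\setminus Z,L).
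\end{equation}

\section{Ample vector bundles and zero loci}

Throughout this section $W$ is a projective variety, $E$ is an ample vector bundle of rank $e\geq1$ on $W$, and $s$ is any section of $E$. We write $Z$ for its zero set and $U=W\setminus Z$. Recall that ampleness is preserved by direct sums and by pull-back along finite morphisms. The following is Sommese's argument \cite{Som78}, \cite[\S7.1]{Laz04}, with coefficients.

\begin{prop}\label{cd}
If $K\in\pD d(U)$, then $H^i(U,K)=0$ for $i\geq d+e$.
\end{prop}

\begin{proof}
Let $\PP(E)$ be the bundle of one-dimensional quotients of $E$. Then $s$ defines a section of the ample line bundle $\oo_{\PP(E)}(1)$, whose non-vanishing locus $B$ is affine. The projection $q:B\to U$ is a locally trivial bundle with fibre $\CC^{e-1}$. Therefore $H^i(U,K)=H^i(B,q^*K)$ and $q^*K\in\pD{d+e-1}(B)$. Now apply Theorem \ref{artin}.
\end{proof}

\begin{corol}\label{nonempty}
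If $\dim W\geq e$, then $Z\neq\emptyset$.
\end{corol}

\begin{proof}
Put $d=\dim W$. If $U=W$, then Proposition \ref{cd} gives $H^{2d}(W,\ZZ)=0$, which is false.
\end{proof}

\begin{corol}\label{faithful}
Suppose that $W$ is normal and irreducible of dimension $n>e$. Then $Z$ is connected and $\pi_1(Z)\to\pi_1(W)$ is surjective. Hence if $T$ and $T'$ are covering spaces of $W$, every isomorphism $T|_Z\simeq T'|_Z$ extends uniquely to an isomorphism $T\simeq T'$.
\end{corol}

\begin{proof}
Let $u:\widetilde W\to W$ be the universal covering and put $L=u_!\ZZ$. Let $\rho:W_1\to W$ be a resolution of singularities and put $Z_1=\rho^{-1}(Z)$. Consider the terms
\[H^a(U,R^b\rho_*\rho^*L)\]
of the Leray spectral sequence for $H^*(W_1\setminus Z_1,\rho^*L)$. For $b=0$ they vanish when $a\geq n+e$, by Proposition \ref{cd}, and so when $a\geq2n-1$. For $b>0$, the sheaf $R^b\rho_*\rho^*L$ is supported where the fibres of $\rho$ have dimension at least $b/2$. This locus has dimension at most $n-1-b/2$, so by \eqref{trivial} these terms also vanish when $a+b\geq2n-1$. By \eqref{lefschetz},
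\[H_i(W_1,Z_1;\rho^*L)=0,\quad i=0,1.\]
The space $\widetilde W\times_WW_1$ is connected, because $\rho$ is proper and has connected fibres by normality. The vanishing therefore says that the preimage of $Z_1$ in this space is non-empty and connected. So is its image $u^{-1}(Z)$. This proves the first assertion, and the second follows by describing covering spaces as $\pi_1$-sets.
\end{proof}

\section{Vanishing in the split case}

In this section and the next, $Y$ is any projective variety and $p:V\to Y$ is the total space of an ample vector bundle $E$ of rank $e\geq1$. Let $X\subset V$ be a compact algebraic subset. The projection $f:X\to Y$ is proper and affine, hence finite.

Let $j:V\setminus X\to V$ be the inclusion. For a weakly constructible sheaf $F$ on $Y$, set
\[C^i_X(F)=H^i_c(V,Rj_*j^*p^!F).\]
Short exact sequences of sheaves give long exact sequences of these groups. The functors involved have finite cohomological dimension, so $C^i_X(F)=0$ for all $i$ beyond a bound independent of $F$. Since $X$ and $Y$ are compact and $Rp_!p^!F\simeq F$, there is an exact sequence
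\begin{equation}\label{les}
\cdots\longrightarrow H^i(X,f^!F)\longrightarrow H^i(Y,F)\longrightarrow C^i_X(F)\longrightarrow H^{i+1}(X,f^!F)\longrightarrow\cdots,
\end{equation}
whose first map is the adjunction map. The conclusion of Theorem \ref{sheaf} is therefore equivalent to
\[C^i_X(F)=0,\quad i\geq t.\]
For the rest of this section we assume $\dim\Supp F\leq d$.

\begin{prop}\label{section}
Suppose that $X$ is locally the common zero set of $r$ regular functions, and that it contains the image of a section $\sigma$ of $E$. Then $C^i_X(F)=0$ for $i\geq d+r-1$.
\end{prop}

\begin{proof}
Put $U=X\setminus\sigma(Y)$. Since $f\circ\sigma$ is the identity, the composition
\[H^i_{\sigma(Y)}(X,f^!F)=H^i(Y,\sigma^!f^!F)\longrightarrow H^i(X,f^!F)\longrightarrow H^i(Y,F)\]
is an isomorphism for every $i$. Thus the second map is surjective, and its kernel is isomorphic to $H^i(U,f^!F)$. By \eqref{les},
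\[C^i_X(F)\simeq H^{i+1}(U,f^!F).\]
Now $U$ is the non-vanishing locus of the section $x\mapsto x-\sigma(f(x))$ of the ample bundle $f^*E$, and $f^!F\in\pD{d+r-e}(X)$ by Lemma \ref{shriek}. By Proposition \ref{cd}, the group on the right vanishes for $i+1\geq d+r$.
\end{proof}

When nothing is known about the equations of $X$, we use a Mayer--Vietoris argument of the kind familiar from the study of cohomological dimension, as in \cite{Lyu93}.

\begin{prop}\label{union}
Suppose that $X=\bigcup_{a\in A}\sigma_a(Y)$ for a finite non-empty set of sections $\sigma_a$ of $E$. Then $C^i_X(F)=0$ for $i\geq2d-\lfloor d/e\rfloor$.
\end{prop}

\begin{proof}
We omit $F$ from the notation. For compact algebraic subsets $X',X''\subset V$, the Mayer--Vietoris triangle for their complements gives an exact sequence
\begin{equation}\label{mv}
C^i_{X'}\oplus C^i_{X''}\longrightarrow C^i_{X'\cup X''}\longrightarrow C^{i+1}_{X'\cap X''}\longrightarrow C^{i+1}_{X'}\oplus C^{i+1}_{X''}.
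\end{equation}
Let $(X_a)_{a\in A}$ be any finite non-empty family of such subsets, and write $X_I=\bigcap_{a\in I}X_a$. We claim that $C^i_{\bigcup X_a}=0$ provided that
\begin{equation}\label{pieces}
C^{i+|I|-1}_{X_I}=0\quad\text{for all non-empty }I\subset A.
\end{equation}
Indeed, fix $b\in A$ and apply \eqref{mv} with $X'=\bigcup_{a\neq b}X_a$ and $X''=X_b$. The claim follows by induction on $|A|$, applied to $(X_a)_{a\neq b}$ in degree $i$ and to $(X_a\cap X_b)_{a\neq b}$ in degree $i+1$.

Take $X_a=\sigma_a(Y)$. Then $p$ maps $X_I$ isomorphically onto
\[Z_I=\{y\in Y\mid\sigma_a(y)=\sigma_b(y)\text{ for all }a,b\in I\}.\]
Comparing \eqref{les} for $X_I$ with the local cohomology sequence of $Z_I\subset Y$, we see that $C^k_{X_I}=0$ if and only if $H^k(Y\setminus Z_I,F)=0$. Put $l=|I|-1$. If $l=0$, then $Y\setminus Z_I$ is empty. If $l\geq1$, then $Z_I$ is the zero set of a section of $E^{\oplus l}$. By Proposition \ref{cd} and \eqref{trivial},
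\[C^k_{X_I}=0\quad\text{if }k\geq d+el\ \text{ or }\ k>2d.\]
Let $m=\lfloor d/e\rfloor$ and $i\geq2d-m$. If $l>m$, then $i+l>2d$. If $l\leq m$, then $d-m\geq(e-1)m\geq(e-1)l$, and so $i+l\geq d+el$. This proves \eqref{pieces}.
\end{proof}

\section{Vanishing in the general case}

Let $g:Y'\to Y$ be a finite surjective morphism. Write $p':V'\to Y'$ for the total space of the ample bundle $g^*E$, write $g_V:V'\to V$ for the induced finite morphism, and put $X'=g_V^{-1}(X)$. For a weakly constructible sheaf $F'$ on $Y'$, proper base change gives $p^!g_*F'\simeq g_{V*}p'^!F'$. Since $g_V$ is finite, it follows that
\begin{equation}\label{basechange}
C^i_X(g_*F')\simeq C^i_{X'}(F').
\end{equation}
The next proposition is modelled on the proof that coherent cohomological dimension descends along finite surjective morphisms \cite{Har68}.

\begin{prop}\label{descent}
Fix integers $d$ and $t$. Suppose that $C^i_{X'}(F')=0$ for all $i\geq t$ and all weakly constructible $F'$ on $Y'$ with $\dim\Supp F'\leq d$. Then $C^i_X(F)=0$ for all $i\geq t$ and all weakly constructible $F$ on $Y$ with $\dim\Supp F\leq d$.
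\end{prop}

\begin{proof}
Let $\mathcal A$ be the abelian category of weakly constructible sheaves on $Y$ with support of dimension at most $d$. Suppose that the conclusion fails, and let $i\geq t$ be the largest integer such that $C^i_X(F)\neq0$ for some $F$ in $\mathcal A$. By maximality, $C^i_X$ takes surjections in $\mathcal A$ to surjections.

By noetherian induction there are closed algebraic subsets
\[Y=Y_0\supset Y_1\supset\cdots\supset Y_N=\emptyset\]
such that, for each $S=Y_k\setminus Y_{k+1}$, the sheaf $F|_S$ is locally constant and $g^{-1}(S)\to S$ is a finite topological covering. Let $F_S$ be the extension by zero of $F|_S$. These sheaves are the graded pieces of a finite filtration of $F$, so $C^i_X(F_S)\neq0$ for some $S$.

Summation over the fibres of $g^{-1}(S)\to S$ defines a morphism
\[g_*g^*F_S\longrightarrow F_S.\]
It is surjective, because the fibres are non-empty. Hence $C^i_X(g_*g^*F_S)\neq0$. By \eqref{basechange} this contradicts the hypothesis for $F'=g^*F_S$.
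\end{proof}

\begin{lemma}\label{galois}
Suppose that $Y$ is normal and irreducible, and that $X$ is non-empty of pure dimension $\dim Y$. Then there is a finite surjective morphism $g:Y'\to Y$, with $Y'$ normal and irreducible, such that:
\begin{enumerate}
\item a finite group $G$ acts on $Y'$ over $Y$, transitively on every fibre of $g$;
\item there are only finitely many $Y$-morphisms $h_a:Y'\to X$, $a\in A$, and
\[f^{-1}(g(y'))=\{h_a(y')\mid a\in A\}\quad\text{for all }y'\in Y'.\]
\end{enumerate}
In particular $X'$ is the union of the images of the sections $\sigma_a$ of $g^*E$ defined by the $h_a$.
\end{lemma}

\begin{proof}
Each irreducible component of $X$ is finite and surjective over $Y$. Choose a finite Galois extension of $\CC(Y)$ containing all their function fields. Let $G$ be its Galois group and $Y'$ the normalization of $Y$ in it. Since $Y$ is normal, $Y=Y'/G$, which gives (1).

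The $Y$-morphisms $Y'\to X$ correspond to the $\CC(Y)$-embeddings of the function fields of the components of $X$ into $\CC(Y')$. They are finite in number, and their images cover $X$. If $f(x)=g(y')$, write $x=h_a(y'')$. Then $g(y'')=g(y')$, so $y''=\gamma y'$ for some $\gamma\in G$. Thus $x$ is the image of $y'$ under the $Y$-morphism $h_a\circ\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sheaf}]
In case (1), take $Y'=X$ and $g=f$. Then $X'$ is locally the common zero set of $r$ regular functions on $V'$, and it contains the image of the tautological section of $f^*E$. So Proposition \ref{section} applies to $X'$. In case (2), take $g$ as in Lemma \ref{galois}, so that Proposition \ref{union} applies to $X'$. In both cases we conclude by Proposition \ref{descent} and \eqref{les}.
\end{proof}

\section{Fundamental groups and homotopy groups}

We now assume the hypotheses of Theorem \ref{sing}. Put $c=n-r+1$ in case (1) and $c=\lfloor n/e\rfloor$ in case (2). Note that $r\geq e$, since $X$ has codimension $e$ in $V$. If $c\leq0$ there is nothing to prove, so assume $c\geq1$.

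Let $u:\widetilde Y\to Y$ be the universal covering and put $\widetilde X=X\times_Y\widetilde Y$. Apply Theorem \ref{sheaf} to $F=u_!\ZZ$ with $d=n$, so that $t=2n-c$. By \eqref{homology},
\begin{equation}\label{universal}
H_i(\widetilde X,\ZZ)\longrightarrow H_i(\widetilde Y,\ZZ)\quad\text{is bijective for $i<c$ and surjective for $i=c$.}
\end{equation}
In particular $\widetilde X$ is connected. Hence $X$ is connected and $\pi_1(X)\to\pi_1(Y)$ is surjective. To prove injectivity we need Grothendieck's connectedness theorem, in the following form.

\begin{theorem}[{\cite[Expos\'e XIII, Th\'eor\`eme 2.1]{Gro68}}]\label{groth}
Let $R$ be a complete noetherian local domain of dimension $N$, and let $W\subset\operatorname{Spec}R$ be the zero set of $r\leq N-2$ elements of the maximal ideal. If $W$ is the union of two closed subsets, neither containing the other, then their intersection has dimension at least $N-r-1$.
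\end{theorem}

\begin{prop}\label{pi1}
If $c\geq2$, then every covering space $T$ of $X$ is the pull-back of a covering space of $Y$.
\end{prop}

\begin{proof}
We use the notation of Lemma \ref{galois}, and write $Z_{ab}$ and $Z_{abk}$ for the subsets of $Y'$ on which the indicated sections agree. Since $c\geq2$, we have $n\geq r+1$ in case (1) and $n\geq2e$ in case (2). In both cases $n>e$.

Put $T_a=h_a^*T$. The maps $h_a$ and $h_b$ agree on $Z_{ab}$, which is the zero set of $\sigma_a-\sigma_b$. By Corollary \ref{faithful}, $Z_{ab}$ is non-empty, and there is a unique isomorphism
\[\varphi_{ab}:T_a\longrightarrow T_b\]
of covering spaces of $Y'$ which is the identity over $Z_{ab}$. In particular $\varphi_{aa}$ is the identity. We first show that these isomorphisms are compatible, and then that they descend.

\medskip\noindent
\emph{Step} 1. We claim that
\begin{equation}\label{cocycle}
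\varphi_{bk}\circ\varphi_{ab}=\varphi_{ak}\quad\text{for all }a,b,k\in A.
\end{equation}
This holds whenever $Z_{abk}\neq\emptyset$, because the two sides then agree on one fibre and $Y'$ is connected. In case (2), Corollary \ref{nonempty} applied to $(g^*E)^{\oplus2}$ shows that $Z_{abk}$ is never empty, and we are done.

In case (1), let $\Gamma$ be the graph with vertex set $A$ in which distinct $b,b'$ are adjacent when $\dim Z_{bb'}\geq e$. We show that $\Gamma$ is connected. Suppose that $A=A_1\sqcup A_2$ with both parts non-empty, and let $X'_1$ and $X'_2$ be the corresponding unions of sections. They meet at some point $v$, since the $Z_{ab}$ are non-empty. They have pure dimension $n$, and their intersection has smaller dimension. As $V'$ is normal, its completed local ring at $v$ is a domain of dimension $n+e\geq r+2$. Theorem \ref{groth} gives
\[\dim(X'_1\cap X'_2)\geq n+e-r-1\geq e.\]
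So some vertex of $A_1$ is adjacent to some vertex of $A_2$, as required.

Now fix $a$ and $k$, and let $b,b'$ be adjacent. Corollary \ref{nonempty}, applied on $Z_{bb'}$, shows that $Z_{abb'}$ and $Z_{bb'k}$ are non-empty. Therefore
\[\varphi_{b'k}\circ\varphi_{ab'}=\varphi_{b'k}\circ\varphi_{bb'}\circ\varphi_{ab}=\varphi_{bk}\circ\varphi_{ab}.\]
Since $\Gamma$ is connected, $\varphi_{bk}\circ\varphi_{ab}$ does not depend on $b$. Taking $b=a$ gives \eqref{cocycle}.

\medskip\noindent
\emph{Step} 2. Let $(x,x')\in X\times_YX$. By Lemma \ref{galois} we can write $x=h_a(y')$ and $x'=h_b(y')$. Define a bijection between fibres of $T$ by
\[\varphi(x,x')=\varphi_{ab}(y'):T_x\longrightarrow T_{x'}.\]
For fixed $y'$ this is independent of $a$ and $b$, by \eqref{cocycle} and because $\varphi_{aa'}$ is the identity over $Z_{aa'}$. For $\gamma\in G$, write $h_a\circ\gamma=h_{a\gamma}$. By uniqueness, $\gamma^*\varphi_{ab}=\varphi_{a\gamma,b\gamma}$. Since $G$ is transitive on the fibres of $g$, it follows that $\varphi(x,x')$ is also independent of $y'$. By \eqref{cocycle},
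\[\varphi(x',x'')\circ\varphi(x,x')=\varphi(x,x'').\]
The resulting map $\varphi:\mathrm{pr}_1^*T\to\mathrm{pr}_2^*T$ is continuous. Indeed, it becomes continuous after pull-back along the proper surjection
\[\coprod_{a,b}(h_a,h_b):\ \coprod_{a,b}Y'\longrightarrow X\times_YX,\]
and every base change of a proper surjection is a quotient map.

Let $T_0$ be the quotient of $T$ by the equivalence relation defined by $\varphi$. Fix $y\in Y$, with $f^{-1}(y)=\{x_1,\dots,x_l\}$. For a small open neighbourhood $N$ of $y$, the set $f^{-1}(N)$ is a disjoint union of neighbourhoods of the $x_i$ on which $T$ is trivial. Choose a trivialization
\[T|_{f^{-1}(N)}\simeq f^{-1}(N)\times T_{x_1}\]
in which all the $\varphi(x_i,x_j)$ are the identity. Since $X\times_YX$ is locally connected, $\varphi$ is given over $N$ by a locally constant function with values in the permutations of $T_{x_1}$. The set where this function is not the identity is closed and misses the fibre over $y$. By properness it becomes empty after shrinking $N$. Then $T_0|_N=N\times T_{x_1}$. Hence $T_0$ is a covering space of $Y$, and $T\simeq f^*T_0$.
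\end{proof}

\begin{proof}[Proof of Theorems \ref{sing} and \ref{main}]
We have seen that $f$ is $1$-connected, so assume $c\geq2$. By Proposition \ref{pi1}, the universal covering of $X$ is pulled back from $Y$. The kernel of $\pi_1(X)\to\pi_1(Y)$ thus acts trivially on its fibre, and so is trivial. Hence $\widetilde X$ and $\widetilde Y$ are both simply connected. By \eqref{universal} and the relative Hurewicz theorem, $\widetilde X\to\widetilde Y$ is $c$-connected, and therefore so is $f$. This proves Theorem \ref{sing}. If $X$ is smooth we may take $r=e$, which gives Theorem \ref{main}.
\end{proof}

\section{Applications}

With integer coefficients available, one can compare invariants that Theorem \ref{laz} does not determine.

\begin{corol}
In the situation of Theorem \ref{laz}, suppose that $n\geq e+2$. Then $f^*$ induces isomorphisms
\[\Pic(Y)\simeq\Pic(X)\quad\text{and}\quad\Br(Y)\simeq\Br(X).\]
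\end{corol}

\begin{proof}
By Theorem \ref{main}, $H_i(V,X;\ZZ)=0$ for $i\leq3$. So $f^*$ is an isomorphism of integral Hodge structures on $H^1$ and $H^2$, and hence an isomorphism on $H^1(\oo)$ and $H^2(\oo)$. The exponential sequence gives the first assertion. By the universal coefficient theorem, the torsion of $H^3(-,\ZZ)$ is dual to that of $H_2(-,\ZZ)$, so $f^*$ is an isomorphism on it too. The second assertion now follows from the natural exact sequence
\[0\longrightarrow\bigl(H^2(W,\ZZ)/\NS(W)\bigr)\otimes\QQ/\ZZ\longrightarrow\Br(W)\longrightarrow H^3(W,\ZZ)_{\rm tors}\longrightarrow0\]
for a smooth projective variety $W$.
\end{proof}

Spectral varieties are natural examples in which the singularities are not under control. Let $\mathcal F$ be a non-zero vector bundle on $Y$, and let $\theta:\mathcal F\to\mathcal F\otimes E$ be an $\oo_Y$-linear map with $\theta\wedge\theta=0$. Then $\mathcal F$ is the direct image of a coherent sheaf on $V$, whose support is the \emph{spectral variety} of $\theta$. It is finite over $Y$, and it has pure dimension $n$ because $\mathcal F$ is torsion-free. So Theorem \ref{sing}(2) applies.

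\begin{corol}
Let $Y$ and $E$ be as in Theorem \ref{laz}, and let $X$ be a spectral variety in $V$. Then $X\to Y$ is $\lfloor n/e\rfloor$-connected. In particular, if $\Omega^1_Y$ is ample, then the spectral variety of every non-zero Higgs bundle on $Y$ is connected, and its fundamental group surjects onto $\pi_1(Y)$.
\end{corol}

There is also a version of Theorem \ref{laz} with coefficients, over a singular base.

\begin{corol}
In the situation of Theorem \ref{sheaf}(1), let $P$ be a perverse sheaf of $\QQ$-vector spaces on $Y$. Then
\[H^i(Y,P)\longrightarrow H^i(X,f^*P)\]
is bijective for $i\leq-r$ and injective for $i=1-r$.
\end{corol}

\begin{proof}
The definition of $C^i_X$ and the sequence \eqref{les} make sense for complexes. The Verdier dual $K$ of $P$ lies in $\pD0(Y)$. By Theorem \ref{sheaf}, $C^{i-j}_X(\mathcal H^jK)=0$ for all $j$ and all $i\geq r-1$. Hence $C^i_X(K)=0$ for $i\geq r-1$. So $H^i(X,f^!K)\to H^i(Y,K)$ is bijective for $i\geq r$ and surjective for $i=r-1$. The statement is the Verdier dual of this.
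\end{proof}

\begin{remark}[Sharpness]\label{sharp}
For $n\geq2$, the Segre variety $\PP^1\times\PP^{n-1}\subset\PP^{2n-1}$ lies in the total space of $\oo(1)^{\oplus(n-1)}$ over $\PP^n$. Here $n-e+1=2$, and $f$ is not injective on $H_2$. So the bound in Theorem \ref{main} cannot be raised in general.

For Theorem \ref{sing}(2), let $E$ be any globally generated ample bundle on $Y$, put $m=\lfloor n/e\rfloor$, and let $X$ be the union of $m+2$ general sections, indexed by $A$. We use the notation of the proof of Proposition \ref{union}, with $F=\ZZ$ and $d=n$. Since $(m+1)e>n$, we have $X_A=\emptyset$. That proof shows that $C^{2n-m+|I|-1}_{X_I}=0$ for all non-empty $I$. So when the sections are removed one at a time, the last term of \eqref{mv} vanishes at each step, and we obtain a surjection
\[C^{2n-m-1}_X\longrightarrow C^{2n}_{X_A}=H^{2n}(Y,\ZZ)=\ZZ.\]
By \eqref{les} and \eqref{homology}, $f$ is not $(m+1)$-connected.
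\end{remark}

\end{document}
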